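\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Fq{\mathbb{F}_q}
\def\OO{\mathcal{O}}
\def\BB{\mathcal{B}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Extension and approximation of maps to hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar, Miyaoka and Mori \cite{KMM}, Hassett and Tschinkel \cite{HT}, Chen and Zhu \cite{CZ}, and Benoist and Wittenberg \cite{BW1,BW2} obtained interpolation and approximation theorems for maps from curves to hypersurfaces of low degree. We prove such theorems for smooth affine sources of any given dimension, as soon as the number of variables exceeds a polynomial in the degree. The only obstruction to extending a morphism from a closed subscheme, or to approximating a holomorphic map by morphisms, then comes from the Picard group.
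\end{abstract}

\maketitle

\section{Notation and statement of the theorems}

Let $k$ be an algebraically closed field of characteristic $0$. Let $f\in k[y_1,\dots,y_N]$ be a form of degree $d\geq 2$ which is nonsingular, that is, whose partial derivatives have no common zero other than $0$. We put
$$
X=\{f=0\}\subset \PP^{N-1},\qquad Y=\{f=1\}\subset \A^N .
$$
Let $S=\Spec A$ be a smooth connected affine $k$-variety. We identify a line bundle $L$ on $S$ with its module of sections. We write $L^{j}$ for its tensor powers and $L^{\oplus N}$ for its direct powers. An element $y\in L^{\oplus N}$ is \emph{unimodular} if its components generate $L$, and we use the same word over any $A$-algebra. A morphism $S\to X$ is given by a line bundle $L$ and a unimodular $y\in L^{\oplus N}$ with $f(y)=0$.

We consider two problems. The first, strong approximation, asks whether a morphism from a closed subscheme of $S$ to $X$ or $Y$ extends to $S$. The second is Runge's problem: for $k=\C$, is a holomorphic map to $X$ or $Y$ a limit of morphisms defined on $S$? For curves one has the following.

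\begin{theo}[Koll\'ar--Miyaoka--Mori \cite{KMM}, Hassett--Tschinkel \cite{HT}]
Suppose that $N>d$ and $\dim S=1$. Every morphism from a closed subscheme of $S$ to $X$ extends to $S$.
\end{theo}

Still for curves, Chen and Zhu \cite{CZ} proved strong approximation for affine complete intersections of low degree, and Runge's problem is treated by Benoist and Wittenberg in \cite{BW1,BW2}. These results come from the deformation theory of curves.

For $\dim S\geq 2$, Demailly, Lempert and Shiffman \cite{DLS,Lem} approximate holomorphic maps by Nash maps, which are multivalued on $S$. Forstneri\v c \cite{For} approximates by morphisms, but the map must already be homotopic to a morphism and the target must be algebraically subelliptic. Smooth cubics of dimension at least $2$ are of this kind \cite{KZ}. However, subellipticity implies unirationality, and the unirationality theorems of \cite{HMP,BR} need $N$ to be at least doubly exponential in $d$. To our knowledge, the extension problem was open for $\dim S\geq 2$ and a general form of any degree $d\geq 3$.

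The purpose of this article is to solve both problems in every dimension, for $N$ large. For $n\geq 1$ put
$$
\nu(n,d)=(15\,n\,d^4)^{3n+2}.
$$

\begin{theo}\label{ext}
Suppose that $\dim S\leq n$ and $N\geq \nu(n,d)$. Let $L$ be a line bundle on $S$, let $b\in L^d$, and let $I\subset A$ be any ideal. Every unimodular solution of $f(y)=b$ in $(L/IL)^{\oplus N}$ lifts to a unimodular solution in $L^{\oplus N}$.

In particular, let $T\subset S$ be any closed subscheme. Every morphism $T\to Y$ extends to $S$. A morphism $\varphi:T\to X$ extends to $S$ if and only if the line bundle $\varphi^*\OO(1)$ does.
\end{theo}

\begin{theo}\label{runge}
Suppose that $k=\C$, $\dim S\leq n$ and $N\geq \nu(n+1,d)$. Let $K\subset S(\C)$ be compact and holomorphically convex.
\begin{enumerate}
\item Every holomorphic map from a neighbourhood of $K$ to $Y(\C)$ is a uniform limit on $K$ of morphisms $S\to Y$.
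\item A holomorphic map $\varphi$ from a neighbourhood of $K$ to $X(\C)$ is a uniform limit on $K$ of morphisms $S\to X$ if and only if $c_1(\varphi^*\OO(1))$ lies in the image of $\Pic(S)\to \check H^2(K,\Z)$.
\end{enumerate}
\end{theo}

Theorem \ref{banach} below is a more general form of the second statement. It allows interpolation and also applies in rigid analytic geometry. For fixed $n$ the bound $\nu(n,d)$ is polynomial in $d$, so the theorems cover hypersurfaces that are not retract rational. For those, a restriction on $\dim S$ in Theorem \ref{ext} is necessary (Remark \ref{sharp}). We have not tried to optimise $\nu(n,d)$.

The proof of Theorem \ref{ext} rests on the circle method over finite fields. Browning and Vishe \cite{BV} used this method to study rational curves on hypersurfaces. The idea of estimating each exponential sum by the dimension of a singular locus, as in \cite{Katz}, was used by Sawin \cite{Saw} for polynomials in one variable. In one variable the frequencies are classified by rational approximation. We classify them instead by the rank of a multiplication pairing, and control this rank by degeneration to monomials. That degeneration needs an equation with constant coefficients. An auxiliary variable $t$ lets us confine the congruence conditions to terms of lower degree, where they are handled by linear algebra.

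Theorem \ref{runge} is deduced as in Artin approximation \cite{Art,Lem}. We factor an analytic solution through a scheme of finite type over $S$, to which Theorem \ref{ext} applies.

\section{A criterion for surjectivity}

\begin{defi}
Let $g$ be a form of degree $d$ on a vector space $E$, over a field in which $d$ is invertible. We write $\rk g$ for the codimension in $E$ of the closed subscheme defined by the partial derivatives of $g$.
\end{defi}

The next lemma is a special case of the results of \cite{Katz}. We give the short reduction to Deligne's theorem.

\begin{lemm}\label{sum}
Let $q$ be a prime power that is prime to $d$ and large in terms of $m$ and $d$. Let $\psi$ be a nontrivial additive character of $\Fq$. Let $g\in\Fq[z_1,\dots,z_m]$ have degree $d$, and let $r$ be the rank of its homogeneous part $g_d$ of degree $d$. Then
$$
\Big|\sum_{z\in\Fq^m}\psi(g(z))\Big|\leq (d-1)^r q^{m-r/2}.
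$$
\end{lemm}

\begin{proof}
A general subspace of dimension $r$ meets the singular locus of $g_d$ only at $0$. By Bertini's theorem, the restriction of $g_d$ to it is nonsingular. Hence the discriminant of $g_d\circ u$ is a nonzero polynomial in the entries of an $m\times r$ matrix $u$. Its degree is bounded in terms of $m$ and $d$. For $q$ large there is therefore such a subspace defined over $\Fq$.

On each of its $q^{m-r}$ cosets, $g$ is a polynomial of degree $d$ in $r$ variables with nonsingular leading form. By \cite[Th.~8.4]{Del}, the sum over each coset has absolute value at most $(d-1)^rq^{r/2}$.
\end{proof}

\begin{prop}\label{crit}
Let $G:E\to F$ be a polynomial map of degree at most $d$ between finite-dimensional $k$-vector spaces, and let $G^{\rm top}$ be its homogeneous part of degree $d$. Suppose that $F^*\setminus\{0\}$ is a disjoint union of constructible sets $Z_0,Z_1,\dots,Z_s$ such that:
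\begin{enumerate}
\item[(a)] for each $\alpha\in Z_0$ there is $v\in E$ for which the directional derivative $\partial_v(\alpha\circ G)$ is a nonzero constant;
\item[(b)] for $i\geq 1$ and $\alpha\in Z_i$ one has $\rk(\alpha\circ G^{\rm top})>2\dim Z_i$.
\end{enumerate}
Then $G$ is surjective.
\end{prop}

\begin{proof}
The hypotheses do not change when a constant is added to $G$. It is therefore enough to show that $G^{-1}(0)$ is not empty. Suppose that it is empty.

The map $G$ and the sets $Z_i$ are defined over a finitely generated subring of $k$. By Chevalley's theorem, after inverting an element of this ring, the following persist over the algebraic closure of each residue field: the partition, the dimensions of the $Z_i$, conditions (a) and (b), and the emptiness of $G^{-1}(0)$. We may also invert $d!$. Choose a finite residue field and let $\Fq$ run through its finite extensions. With $m=\dim E$, orthogonality of characters gives
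$$
q^{\dim F}\cdot\#\,G^{-1}(0)(\Fq)=\sum_{\alpha\in F^*(\Fq)}\ \sum_{z\in E(\Fq)}\psi(\alpha(G(z))).
$$

The term $\alpha=0$ equals $q^m$. Let $\alpha\in Z_0(\Fq)$. The condition $\partial_v(\alpha\circ G)=1$ is a system of linear equations in $v$, so it has a solution over $\Fq$. The characteristic exceeds $d$, so $\alpha(G(z+\lambda v))=\alpha(G(z))+\lambda$, and the inner sum vanishes. For $i\geq1$ the set $Z_i(\Fq)$ has $O(q^{\dim Z_i})$ elements. By (b) and Lemma \ref{sum}, each contributes $O(q^{m-\dim Z_i-1/2})$.

The total is $q^m+O(q^{m-1/2})$. This is positive for large $q$, a contradiction.
\end{proof}

\section{Two estimates by degeneration to monomials}\label{mon}

\subsection{Notation}
Fix integers $n\geq1$ and $D\geq d$. Let
$$
B=k[x_0,\dots,x_n,\,x'_0,\dots,x'_{2n+1}]
$$
be the bigraded coordinate ring of $\PP^n\times\PP^{2n+1}$. Put
$$
\kappa=3n+1,\qquad \mu=(1,0),\qquad \delta=(D,D).
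$$
A monomial of given bidegree is determined by the exponents of the variables other than $x_0$ and $x_0'$. We write these as $\gamma=(\gamma',\gamma'')\in\N^n\times\N^{2n+1}=\N^\kappa$ and call $\gamma$ the \emph{exponent} of the monomial. Inequalities and integer parts of vectors are taken coordinatewise, and $|\cdot|$ denotes the sum of the coordinates.

Let $\tau$ be a new variable. We use the following subspaces of $B[\tau]$:
$$
W=\bigoplus_{j=1}^d B_{\mu+2j\delta}\,\tau^{d-j},\qquad
W'=\bigoplus_{j=1}^d B_{\mu+(2j-1)\delta}\,\tau^{d-j},\qquad
\Pi=\bigoplus_{e=d}^{d^2} B_{d\mu+(2e-1)\delta}\,\tau^{d^2-e}.
$$
They satisfy $B_\delta\cdot W'\subset W$ and $W^{d-1}\cdot W'\subset\Pi$. The monomials of $\Pi$ are labelled by pairs $(e,\gamma)$.

\subsection{Fixed subspaces}
Let $\Gamma$ be the group of automorphisms of $B[\tau]$ generated by the rescalings of the individual variables and by the substitutions
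$$
x_0\mapsto x_0+l(x_1,\dots,x_n),\qquad
x'_0\mapsto x'_0+l'(x'_1,\dots,x'_{2n+1}),\qquad
\tau\mapsto\tau+h,
$$
with $l,l'$ linear forms and $h\in B_{2\delta}$. It is a connected solvable algebraic group. It preserves $W$, $W'$, $\Pi$ and every bigraded piece of $B$.

By Borel's fixed point theorem, the closure of every $\Gamma$-orbit in a Grassmannian of one of these spaces contains a fixed point. This is the usual passage to a generic initial subspace.

\begin{lemm}\label{fixed}
A $\Gamma$-stable subspace $U\subset\Pi$ is spanned by monomials. If it contains $(e,\gamma)$, it contains every monomial $(e_1,\gamma_1)$ of $\Pi$ with $e_1\geq e$ and $\gamma_1\geq\gamma$. The same holds, without the index $e$, for $\Gamma$-stable subspaces of $B_\delta$.
\end{lemm}

\begin{proof}
Distinct monomials have distinct characters under the rescalings, which gives the first assertion.

Next, $U$ is stable under the derivations $(x_0x_0')^{2D}\partial/\partial\tau$, $x_i\,\partial/\partial x_0$ and $x_i'\,\partial/\partial x_0'$, where $i\geq1$. The first raises $e$ by one, and each of the others raises one coordinate of $\gamma$ by one. Apply them to raise $e$ to $e_1$, and then $\gamma$ to $\gamma_1$. At each step the variable being differentiated occurs in the monomial. Since $k$ has characteristic $0$, the result is not zero.
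\end{proof}

\subsection{Squares}

\begin{lemm}\label{square}
Let $J\subset B_\delta$ be a subspace of codimension $\rho$, and let $1\leq e\leq d^2$. The subspace $J^2\cdot B_{d\mu+(2e-2)\delta}$ has codimension at most $(3d^2)^\kappa\rho$ in $B_{d\mu+2e\delta}$.
\end{lemm}

\begin{proof}
This codimension is a $\Gamma$-invariant and upper semicontinuous function of $J$. We may therefore assume that $J$ is $\Gamma$-stable. Let $\Sigma$ be the set of exponents of the $\rho$ monomials of $B_\delta$ that are not in $J$.

Let $u$ be a monomial of $B_{d\mu+2e\delta}$, with exponent $\gamma$. Then $|\gamma'|,|\gamma''|\leq 3d^2D$. So $\beta=\lfloor\gamma/3d^2\rfloor$ is the exponent of a monomial of $B_\delta$, and $2\beta\leq\gamma$. By distributing the remaining variables of $u$, we can write $u=u_1u_2u_3$, where $u_1,u_2$ are monomials of $B_\delta$ with exponents $\geq\beta$.

If $\beta\notin\Sigma$, Lemma \ref{fixed} gives $u_1,u_2\in J$. Finally, there are at most $(3d^2)^\kappa\rho$ exponents $\gamma$ for which $\beta\in\Sigma$.
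\end{proof}

\subsection{Gradients}

\begin{lemm}\label{grad}
Let $g$ be a nonsingular form of degree $d$ in $N'$ variables over $k$, and let $U\subset\Pi$ be a subspace of codimension $\rho$. Put
$$
C(U)=\{z\in W^{\oplus N'}\mid (\partial_ig)(z)\cdot W'\subset U\ \text{ for all } i\}.
$$
Then
$$
\codim C(U)\ \geq\ \frac{N'\rho}{d^2\,\big((\kappa+1)d^2\big)^\kappa}.
$$
\end{lemm}

\begin{proof}
The sets $C(U)$ form a closed family of cones over the Grassmannian. Their dimension is therefore upper semicontinuous in $U$. It is also $\Gamma$-invariant, because $g$ has constant coefficients. So we may assume that $U$ is $\Gamma$-stable.

Let $\Sigma$ be the set of the $\rho$ monomials of $\Pi$ that are not in $U$, and put $R=(\kappa+1)d^2$. Let $(e,\gamma)\in\Sigma$ and $\beta=\lfloor\gamma/R\rfloor$. Since $D\geq d$, we have $|\gamma'|,|\gamma''|\leq 2d^2D$. Hence $\beta$ is the exponent of a monomial of $B_{\mu+2\delta}$.

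Let $z=\sum_j z_j\tau^{d-j}\in C(U)$. We claim that the coefficient of $\beta$ in $z_1$, which is a vector of $k^{N'}$, is zero.

Suppose that it is not. Then $\beta$ lies in the Newton polytope of the vector-valued polynomial $z_1$. By Carath\'eodory's theorem, $\beta$ is a convex combination of at most $\kappa+1$ vertices. One of them, say $\omega$, has weight at least $1/(\kappa+1)$. All coordinates are nonnegative, so $\omega\leq(\kappa+1)\beta$. It follows that
\begin{equation}\label{ineq}
(d-1)\,\omega\leq R\beta\leq\gamma .
\end{equation}

Let $a\in k^{N'}\setminus\{0\}$ be the coefficient of $\omega$ in $z_1$. As $g$ is nonsingular, $(\partial_ig)(a)\neq0$ for some $i$. As $\omega$ is a vertex, $(\partial_ig)(a)$ is the coefficient of $(d-1)\omega$ in $(\partial_ig)(z_1)$. Now
$$
(\partial_ig)(z)\cdot x_0^{D+1}x_0'^{\,D}\,\tau^{d-1}\in U,
$$
and only $z_1$ contributes to the component of index $d$ of this element. Since $U$ is spanned by monomials, it contains $(d,(d-1)\omega)$. By (\ref{ineq}) and Lemma \ref{fixed} it contains $(e,\gamma)$. This contradiction proves the claim.

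The map $(e,\gamma)\mapsto\beta$ has fibres of cardinality at most $d^2R^\kappa$. Each $\beta$ in its image forces $N'$ coordinates of $z$ to vanish, which gives the bound.
\end{proof}

\section{The key theorem}

\begin{theo}\label{key}
Suppose that $\dim S\leq n$ and $N\geq\nu(n,d)$. Let $L$ be a line bundle on $S$, let $y\in L^{\oplus N}$ be unimodular, and let $c\in L^d$. There are $z_1,\dots,z_d\in L^{\oplus N}$ such that
$$
f(y+tz_1+\dots+t^dz_d)=f(y)+t\,c
$$
identically in $t$, and such that $y+tz_1+\dots+t^dz_d$ is unimodular on $S\times\A^1$.
\end{theo}

\begin{proof}
\emph{Step 1: compactification.}
Embed $S$ in an affine space and take its projective closure. By Hironaka's theorems, a sequence of blow-ups with centres outside $S$ gives a smooth projective variety $V\supset S$ on which $y$ extends to a morphism $V\to\PP^{N-1}$. Let $M$ be the pull-back of $\OO(1)$. Then $M|_S=L$, and $y$ extends to a nowhere vanishing section of $M^{\oplus N}$.

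There is an effective ample divisor on $V$ with support $V\setminus S$. Indeed, take a large multiple of the pull-back of the hyperplane at infinity, and add a relatively ample divisor supported outside $S$. Passing to a multiple, we obtain an ample line bundle $H$ and a section $\sigma$ of $H$ such that $S=\{\sigma\neq0\}$ and $H\otimes M^{-1}$ is very ample.

Choose a general subspace $\Lambda\subset k^N$ of dimension $N'=N-n-1$. It has the following properties.
\begin{enumerate}
\item The image of $V$ does not meet $\PP(\Lambda)$, because $\dim V\leq n$.
\item The form $g=f|_\Lambda$ is nonsingular, by Bertini's theorem.
\item The map of vector bundles $df_y:M\otimes\Lambda\to M^d$ is surjective. Indeed, since $f$ is nonsingular, $df_y$ defines a morphism from $V$ to the dual projective space. Its image misses the general $n$-plane $\PP(\Lambda^\perp)$, because $2n<N-1$.
\end{enumerate}

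By (1), projection from $\PP(\Lambda)$ gives a morphism $V\to\PP^n$ under which $\OO(1)$ pulls back to $M$. As $V$ is smooth of dimension at most $n$, a general choice of $2n+2$ sections of $H\otimes M^{-1}$ embeds it in $\PP^{2n+1}$. We get a closed embedding
$$
V\subset\PP^n\times\PP^{2n+1},\qquad \OO(1,0)|_V=M,\qquad\OO(1,1)|_V=H .
$$
Fix $D\geq d$ so large that the following hold. The first two follow from Serre's vanishing theorem.
\begin{enumerate}
\item[(4)] The restriction $B_{i\mu+j\delta}\to H^0(V,M^i\otimes H^{jD})$ is surjective for $0\leq i\leq d$ and $j\geq1$.
\item[(5)] The map $df_y:H^0(V,M\otimes H^{jD})\otimes\Lambda\to H^0(V,M^d\otimes H^{jD})$ is surjective for $j\geq1$.
\item[(6)] The section $c\,\sigma^{2D}$ of $M^d\otimes H^{2D}$ extends from $S$ to $V$.
\end{enumerate}

\smallskip
\emph{Step 2: a polynomial map.}
With the notation of Section \ref{mon}, put
$$
E=W\otimes\Lambda,\qquad F=\bigoplus_{e=1}^{d^2}H^0(V,M^d\otimes H^{2eD}).
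$$
For $z=\sum_jz_j\tau^{d-j}\in E$ write $z(t)=\sum_{j=1}^dt^jz_j|_V$. Define $G=(G_e)_e:E\to F$ by
$$
f(y+z(t))=f(y)+\sum_{e=1}^{d^2}G_e(z)\,t^e .
$$
This map has degree at most $d$, and the components of $G^{\rm top}(z)$ are the coefficients of $g(z(t))$.

It suffices to prove that $G$ is surjective. Indeed, take $z$ with $G(z)=(c\,\sigma^{2D},0,\dots,0)$. The sections $z_j/\sigma^{2jD}$ over $S$ then satisfy the required identity. They take values in $\Lambda$, and $y$ is nowhere zero modulo $\Lambda$ by (1). This gives unimodularity.

We apply Proposition \ref{crit}. By (4), an element $\alpha\in F^*$ may be viewed as a family of linear forms $\alpha_e$ on $B_{d\mu+2e\delta}$. Put
\begin{align*}
J(\alpha)&=\{h\in B_\delta\mid \alpha_e(h\cdot B_{d\mu+(2e-1)\delta})=0\ \text{ for } 1\leq e\leq d^2\},\\
J^+(\alpha)&=\{h\in B_\delta\mid \alpha_e(h\cdot B_{d\mu+(2e-1)\delta})=0\ \text{ for } d\leq e\leq d^2\}.
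\end{align*}
Then $J(\alpha)\subset J^+(\alpha)$. Let $Z_0$ be the set of $\alpha$ for which the inclusion is strict. For $\rho\geq1$, let $Z_\rho$ be the set of $\alpha$ for which $J(\alpha)=J^+(\alpha)$ and this subspace has codimension $\rho$. These sets are defined by rank conditions, so they are constructible. They partition $F^*\setminus\{0\}$, because $J(\alpha)=B_\delta$ only for $\alpha=0$.

\smallskip
\emph{Step 3: condition (a).}
Let $\alpha\in Z_0$ and $h\in J^+(\alpha)\setminus J(\alpha)$. Let $e$ be the largest index with $\alpha_e(h\cdot B_{d\mu+(2e-1)\delta})\neq0$. Then $e<d$. By (4) and (5) there is $w\in B_{\mu+(2e-1)\delta}\otimes\Lambda$ with $\alpha_e(h\cdot df_y(w))\neq0$.

Put $v=hw\,\tau^{d-e}\in E$. Then
$$
\sum_{i}\partial_vG_i(z)\,t^i=t^e\,h\cdot df_{y+z(t)}(w).
$$
Thus $\partial_vG_i=0$ for $i<e$, and $\partial_vG_e=h\cdot df_y(w)$. For $i>e$, the section $\partial_vG_i(z)$ lies in $h\cdot H^0(V,M^d\otimes H^{(2i-1)D})$. It is killed by $\alpha_i$, by (4) and the choice of $e$. So $\partial_v(\alpha\circ G)$ is the nonzero constant $\alpha_e(h\cdot df_y(w))$.

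\smallskip
\emph{Step 4: the dimension of $Z_\rho$.}
Consider the bilinear form
$$
B_\delta\times\bigoplus_{e=1}^{d^2}B_{d\mu+(2e-1)\delta}\longrightarrow k,\qquad
\big(h,(p_e)_e\big)\longmapsto\sum_e\alpha_e(hp_e).
$$
It depends linearly on $\alpha$. For $\alpha\in Z_\rho$ it has rank $\rho$ and left kernel $J=J(\alpha)$. Its right kernel contains $\bigoplus_eJ\cdot B_{d\mu+(2e-2)\delta}$.

At a form of rank $\rho$, the tangent space to the variety of forms of rank $\rho$ consists of the forms that vanish on the product of the two kernels. So if $\alpha'\in F^*$ is tangent at $\alpha$ to the locus where the rank is $\rho$, then $\alpha'_e$ kills $J^2\cdot B_{d\mu+(2e-2)\delta}$ for every $e$. Lemma \ref{square} gives
\begin{equation}\label{dimZ}
\dim Z_\rho\leq d^2(3d^2)^\kappa\rho .
\end{equation}

\smallskip
\emph{Step 5: condition (b).}
Let $\alpha\in Z_\rho$ with $\rho\geq1$. Let $\alpha^+$ be the linear form on $\bigoplus_{e=d}^{d^2}B_{d\mu+2e\delta}\,\tau^{d^2-e}$ with components $\alpha_d,\dots,\alpha_{d^2}$. Then $\alpha(G^{\rm top}(z))=\alpha^+(g(z))$, where $g(z)$ is computed in $B[\tau]$.

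The pairing $(h,p)\mapsto\alpha^+(hp)$ on $B_\delta\times\Pi$ has left kernel $J^+(\alpha)$. Its right kernel $U\subset\Pi$ therefore has codimension $\rho$.

Choose a basis of $\Lambda$. If $z$ is a singular point of $\alpha\circ G^{\rm top}$, then $\alpha^+\big((\partial_ig)(z)\cdot W\big)=0$ for all $i$. Since $B_\delta\cdot W'\subset W$, this implies $z\in C(U)$. By Lemma \ref{grad},
\begin{equation}\label{rank}
\rk(\alpha\circ G^{\rm top})\geq\frac{N'\rho}{d^2\big((\kappa+1)d^2\big)^\kappa}.
\end{equation}
Comparing (\ref{dimZ}) and (\ref{rank}), condition (b) holds provided that
$$
N-n-1>2\,(3\kappa+3)^\kappa\,d^{4\kappa+4}.
$$
As $3\kappa+3=9n+6\leq15n$, the right-hand side is at most $\frac{2}{15}\nu(n,d)$. The inequality therefore follows from $N\geq\nu(n,d)$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Extension}

\begin{proof}[Proof of Theorem \ref{ext}]
Lift the given solution to some $y\in L^{\oplus N}$. We first make $y$ unimodular. Let $s_1,\dots,s_r$ generate $IL$, and consider the lifts
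\begin{equation}\label{move}
y+s_1w_1+\dots+s_rw_r,\qquad w_j\in k^N .
\end{equation}
None of them vanishes at a point of $\Spec A/I$. For a closed point $x$ outside $\Spec A/I$, the tuples $(w_j)$ for which (\ref{move}) vanishes at $x$ form an affine subspace of codimension $N$. Since $N>\dim S$, a general lift (\ref{move}) is unimodular. We replace $y$ by such a lift.

Write $b-f(y)=a_1c_1+\dots+a_mc_m$ with $a_i\in I$ and $c_i\in L^d$. Apply Theorem \ref{key} to $y$ and $c_1$, and put $t=a_1$. We obtain a unimodular $y'\equiv y \pmod I$ with $f(y')=f(y)+a_1c_1$. Repeating this with $c_2,\dots,c_m$ gives the required solution.

The assertion about $Y$ is the case $L=A$, $b=1$. For $X$ the condition is clearly necessary. It is sufficient by the case $b=0$, with $L$ an extension of $\varphi^*\OO(1)$.
\end{proof}

\subsection{Approximation}

In this subsection $k$ is moreover complete for a nontrivial absolute value, archimedean or not. Let $\BB$ be a commutative Banach $k$-algebra, and let $A\to\BB$ be a $k$-algebra homomorphism with dense image.

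For a line bundle $L$ on $S$, the module $L_\BB=L\otimes_A\BB$ is a direct summand of a finite free $\BB$-module. We give it the induced topology. The image of $L$ in $L_\BB$ is dense.

\begin{theo}\label{banach}
Suppose that $\dim S\leq n$ and $N\geq\nu(n+1,d)$. Let $b\in L^d$ and let $I\subset A$ be an ideal. Let $y_*\in L^{\oplus N}$ reduce modulo $I$ to a unimodular solution of $f=b$. Let $\eta\in L_\BB^{\oplus N}$ be unimodular, with
$$
f(\eta)=b,\qquad \eta-y_*\in I\cdot L_\BB^{\oplus N}.
$$
Then $\eta$ is a limit of unimodular elements $y\in L^{\oplus N}$ with $f(y)=b$ and $y\equiv y_*\pmod I$.
\end{theo}

\begin{proof}
Since $f$ is nonsingular and $\eta$ is unimodular, the elements $(\partial_if)(\eta)$ generate $L_\BB^{d-1}$. This is checked modulo each maximal ideal of $\BB$. So there is $\omega\in(L_\BB^{1-d})^{\oplus N}$ with $df_\eta(\omega)=1$.

By density, choose $y_0\in y_*+I\cdot L^{\oplus N}$ close to $\eta$, and $v\in(L^{1-d})^{\oplus N}$ close to $\omega$. A small general perturbation of the form (\ref{move}) makes $y_0$ unimodular. Since $N-1>\dim S$, a small general perturbation of $v$ then makes $y_0$ and $v$ linearly independent at every point of $S$.

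Let $S'$ be the total space of $L^d$ and let $\lambda$ be its tautological section. It is a smooth affine variety of dimension at most $n+1$, on which $y_0+\lambda v$ is unimodular. Let $T'\subset S'$ be the zero scheme of
$$
f(y_0+\lambda v)-b=c_0+c_1\lambda+\dots+c_d\lambda^d,\qquad c_j\in L^{d(1-j)}.
$$
By Theorem \ref{ext} there is a unimodular solution $\Phi$ of $f=b$ on $S'$ that agrees with $y_0+\lambda v$ on $T'$. It is a polynomial $\Phi(\lambda)=\sum_j\Phi_j\lambda^j$, with $\Phi_j\in(L^{1-dj})^{\oplus N}$.

We now find a $\BB$-point of $T'$. As $(y_0,v)$ tends to $(\eta,\omega)$, we have $c_0\to0$ and $c_1\to1$, and the other $c_j$ stay bounded. The elements $c_0^{j-1}c_j$ belong to $A$. If $(y_0,v)$ is close enough to $(\eta,\omega)$, the contraction principle gives $u\in\BB$, close to $1$, with
$$
1-c_1u+\sum_{j=2}^d(-1)^jc_0^{j-1}c_j\,u^j=0 .
$$
Multiplying by $c_0$ shows that $\lambda=-c_0u$ is a $\BB$-point of $T'$ over $S$. Hence
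$$
\Phi(-c_0u)=y_0-c_0u\,v,
$$
and this is as close to $\eta$ as we wish.

Now fix $y_0$, $v$ and $\Phi$, and choose $u'\in A$ close to $u$. Then $y=\Phi(-c_0u')\in L^{\oplus N}$ is a unimodular solution of $f=b$. It is close to $\Phi(-c_0u)$, because $\Phi$ is a polynomial.

Finally, $c_0=f(y_0)-b$ lies in $IL^d$. So over $\Spec A/I$ the section $\lambda=-c_0u'$ is the zero section, and it factors through $T'$. Therefore $y\equiv y_0\equiv y_*\pmod I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Let $\BB$ be the closure of the image of $A$ in the algebra of continuous functions on $K$. By the Oka--Weil theorem, $\BB$ contains every function that is holomorphic near $K$. Assertion (1) is Theorem \ref{banach} with $L=A$, $b=1$ and $I=A$.

We turn to (2). Two sufficiently close maps from $K$ to the compact manifold $X(\C)$ are homotopic, so the condition is necessary.

Conversely, suppose that $c_1(\varphi^*\OO(1))=c_1(L)$ in $\check H^2(K,\Z)$ for some $L\in\Pic(S)$. The compact set $K$ has a basis of Stein neighbourhoods, so the equality holds on one of them, say $\Omega$. Line bundles on $\Omega$ are determined by their first Chern class. Hence $\varphi$ is given on $\Omega$ by a nowhere vanishing holomorphic section $\eta$ of $L^{\oplus N}$ with $f(\eta)=0$. By Cartan's Theorem B, $\eta$ is unimodular over $\OO(\Omega)$, hence over $\BB$. Apply Theorem \ref{banach} with $b=0$ and $I=A$.
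\end{proof}

\begin{rema}
For $k$ non-archimedean, Theorem \ref{banach} applies to the affinoid algebra $\BB$ of any Weierstrass domain in $S^{\rm an}$. It then gives the rigid analytic form of Runge's theorem.
\end{rema}

\subsection{Complements}

\begin{coro}
Suppose that $\dim S\leq n$ and $N\geq\nu(n+1,d)$. Every line bundle on $S$ is of the form $\varphi^*\OO(1)$ for some morphism $\varphi:S\to X$. Two morphisms give isomorphic line bundles if and only if they are the restrictions to $S\times\{0\}$ and $S\times\{1\}$ of a morphism $S\times\A^1\to X$.
\end{coro}

\begin{proof}
Apply Theorem \ref{ext} with $b=0$, first to $\emptyset\subset S$ and then to $S\times\{0,1\}\subset S\times\A^1$. The converse implication follows from $\Pic(S\times\A^1)=\Pic(S)$.
\end{proof}

\begin{rema}\label{sharp}
Let $k=\C$ and fix $n$. For $d$ large we can choose $N$ with $\nu(n+1,d)\leq N\leq2^{d-2}$. By Schreieder's theorem \cite{Sch}, a very general hypersurface of dimension $m\geq3$ and degree at least $\log_2m+2$ has no decomposition of the diagonal. So a very general $X$ in this range is not retract rational.

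For such an $X$, the inclusion in $X$ of the affine chart $X\cap\A^{N-1}$ does not extend to a morphism $\A^{N-1}\to X$. Thus $X$ has the extension property of Theorem \ref{ext} for all smooth affine sources of dimension at most $n$, but not for the source $\A^{N-1}$.
\end{rema}

\end{document}
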